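\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\ball}{\mathsf{Ball}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\dav}{d_{\mathsf{av}}}
\newcommand{\dmax}{d_{\max}}
\newcommand{\mU}{\mathcal U}
\newcommand{\ftfl}{$\mathsf{FTFL}$}

\title{An Optimal Approximation Algorithm for\\ Fault-Tolerant Facility Location}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximability of metric fault-tolerant facility location, in which each client $j$ must be connected to $r_j\ge 1$ distinct open facilities and pays the sum of the distances to them. We give a randomized LP rounding algorithm with ratio $\alpha_*\approx 1.463$, where $\alpha_*=1+2e^{-\alpha_*}$. No smaller ratio is possible unless $\mathrm P=\mathrm{NP}$, even when all $r_j$ equal $1$. The best previous ratio was $1.7245$ for arbitrary requirements and $1.52$ for uniform ones. The result allows a nonincreasing weight vector for each client, and it shows that the integrality gap of the natural LP is exactly $\alpha_*$.

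The ratio $\alpha_*$ was recently reached for ordinary facility location, through a rounding theorem whose fault-tolerant analogue is false. Our algorithm is different, and it also gives a short, self-contained proof for that case.
\end{abstract}

\section{Introduction}

Uncapacitated facility location (UFL) is among the most studied problems in approximation algorithms. An instance consists of a set $F$ of facilities and a set $C$ of clients in a metric space, with an opening cost $f_i\ge 0$ for each facility. We open some facilities and connect each client to one of them, so as to minimize the total opening cost plus the total connection distance. Guha and Khuller~\cite{GK99} showed that UFL is hard to approximate within any factor below
\[
\alpha_*=1.4630555\ldots,\qquad\text{the solution of }\ \alpha_*=1+2e^{-\alpha_*}.
\]
The bound holds under $\mathrm P\neq\mathrm{NP}$ (see~\cite{Vygen05}), and the integrality gap of the natural LP is also at least $\alpha_*$ (see~\cite{HMM26}). A long sequence of algorithms, including \cite{STA97,CS03,JMS02,MYZ06,BA10}, led to the ratio $1.488$ of Li~\cite{Li13}. The remaining gap was closed in 2026. Building on the iterative rounding of Byrka et al.~\cite{BGH26a}, a preprint of OpenAI~\cite{OAI26} gave a $(1+2/e+\epsilon)$-approximation for $k$-median. As noted in~\cite{BGH26b}, its rounding yields the ratio $\alpha_*+\epsilon$ for UFL. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM26} then removed the $\epsilon$.

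In \emph{fault-tolerant facility location} (\ftfl), client $j$ has a requirement $r_j\le |F|$ and must be connected to $r_j$ distinct open facilities. Its service cost is the sum of the $r_j$ distances. More generally, $j$ may have weights $\omega_j^{(1)}\ge\dots\ge\omega_j^{(r_j)}\ge0$ and pay $\omega_j^{(t)}$ times the distance to its $t$th closest open facility, summed over $t$. Jain and Vazirani~\cite{JV03} introduced the problem and obtained a logarithmic ratio. The ratio was lowered to $2.408$ by Guha, Meyerson and Munagala~\cite{GMM03}, to $2.076$ by Swamy and Shmoys~\cite{SS08}, and to $1.7245$ by Byrka, Srinivasan and Swamy~\cite{BSS10}. To our knowledge, the last bound has not been improved since 2010. When all requirements are equal, the ratio $1.52$ is known~\cite{SS08}. Hajiaghayi, Hu, Li, Li and Saha~\cite{HHLLS14}, whose paper is the starting point of this work, gave a $3.16$-approximation for weights that need not be monotone, and the first constant ratio for fault-tolerant $k$-median with arbitrary requirements. These results leave open a basic question: does fault tolerance make facility location any harder to approximate?

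\subsection{Our Results}

We show that, for the standard objective and for all nonincreasing weights, it does not.

\begin{theorem}\label{thm:main}
There is a randomized algorithm for \ftfl, with arbitrary requirements and nonincreasing weights, that runs in expected polynomial time and returns a feasible solution of expected cost at most $\alpha_*$ times the value of the natural LP relaxation. In particular, the integrality gap of this relaxation is exactly $\alpha_*$.
\end{theorem}

The theorem assumes exact arithmetic with the constant $\alpha_*$. On a Turing machine we use a rational number just above $\alpha_*$, and obtain the ratio $\alpha_*+\epsilon$ in expected time polynomial in the input size and $\log(1/\epsilon)$. The rounding does not look at the opening costs, the requirements or the weights, and its guarantee holds for each facility and each client separately (Theorem~\ref{thm:rounding}). It also gives the optimal bifactor guarantee $(\gamma,1+2e^{-\gamma})$ for every $\gamma\ge\alpha_*$ (Theorem~\ref{thm:bifactor}).

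The known route to $\alpha_*$ for UFL first rounds the LP solution with no loss in opening cost and a factor $1+2/e$ in service cost, and then opens more facilities. With fault tolerance, no rounding that preserves the opening probabilities achieves this (Fact~\ref{fact:barrier}). We return instead to the older approach of scaling the LP solution and grouping it into \emph{bundles}, each of which opens one facility. Bundles suit fault tolerance, because a bundle that takes fractional facilities away from a client takes at most one unit and leaves one backup facility nearby.

The weakness of this approach is that no single scaling factor serves all clients. A client whose fractional facilities are all at the same distance needs the full factor $\alpha_*$. A client with, say, $60\%$ of its assignment very close to it needs a larger factor, so that the close part can become a bundle by itself. Li~\cite{Li13} draws the factor at random. This helps the second client but hurts the first, whose cost bound $1+2e^{-\gamma}$ is strictly convex in the factor $\gamma$.

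Our main idea is to \emph{make the random choice of the scaling factor local}. Every piece of a facility starts with the factor $1.91$. In each round we find the tightest set of scaled size one and toss a biased coin. On success the set becomes a bundle. On failure we slightly lower the factors inside this set only, and try again. The factors never fall below $4/3$, and on average a piece is used with factor $\alpha_*$. Since one toss creates at most one bundle, the number of facilities opened in any region is at least as concentrated as a Poisson variable of the same mean. So the first client loses nothing, while the second has many chances to get its own bundle. The floor of $4/3$ gives the clients with larger requirements enough backups.

A facility may be spread over several bundles, but it can be opened only once. We deal with this in a separate step, which removes all repetitions without increasing any client's expected cost.

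\subsection{Other Related Work}

Several ingredients come from earlier work. Comparing the open facilities with an independent sample, and falling back on a nearby cluster, is the analysis of Chudak and Shmoys~\cite{CS03}. Ranking clusters by maximum plus average distance is due to Byrka and Aardal~\cite{BA10}, and our Lemma~\ref{lem:backup} refines their main distance bound. Recomputing the best bundle from the remaining facilities follows the adaptive clustering of Yan and Chrobak~\cite{YC15}, which is also used in~\cite{HHLLS14}. Tracking a client by a potential that involves a backup distance is in the spirit of~\cite{BGH26a,OAI26,HMM26}, although the process and the potential are different and we use no result of those papers. The pairwise steps in Section~\ref{sec:round} are a form of dependent rounding~\cite{Srinivasan01}, which was brought to \ftfl\ in~\cite{BSS10}.

In fault-tolerant facility placement, several facilities may be opened at one site. Yan and Chrobak~\cite{YC15} gave a $1.575$-approximation, and Rybicki and Byrka~\cite{RB14} obtained ratios that improve as the smallest requirement grows. By copying each site, Theorem~\ref{thm:main} gives the optimal ratio $\alpha_*$ for this problem when the requirements are polynomially bounded.

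\section{Fault Tolerant Facility Location}

Let $\ball(j,t)=\{i\in F: d(i,j)\le t\}$. For $y\in[0,1]^F$, a client $j$ and an integer $r\le y(F)$, define
\begin{equation}\label{eq:D}
D_r(j,y)=\min\Big\{\sum_{i\in F}d(i,j)x_{i}:\ \sum_{i\in F}x_{i}=r,\ 0\le x_{i}\le y_i\Big\}
=\int_0^\infty\big(r-y(\ball(j,t))\big)^+\,dt .
\end{equation}
For a set or multiset $S$ of facilities we define $D_r(j,S)$ by the same integral, with $y$ replaced by the vector of multiplicities. It is the sum of the $r$ smallest distances from $j$ to $S$, and is infinite if $|S|<r$. Put $\omega_j^{(r_j+1)}=0$. The natural LP relaxation of \ftfl\ is
\begin{equation}\label{eq:lp}
\min\ \sum_{i\in F}f_iy_i+\sum_{j\in C}\sum_{r=1}^{r_j}\big(\omega_j^{(r)}-\omega_j^{(r+1)}\big)D_r(j,y)
\qquad\text{s.t.}\quad y\in[0,1]^F,\quad y(F)\ge\max_j r_j .
\end{equation}
For unit weights the term of client $j$ is just $D_{r_j}(j,y)$. All coefficients in \eqref{eq:lp} are nonnegative, so Theorem~\ref{thm:main} follows from the next statement.

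\begin{theorem}\label{thm:rounding}
Let $\alpha\in[\alpha_*,3/2]$ and $y\in[0,1]^F$. In expected polynomial time we can sample a set $S\subseteq F$ such that
\begin{enumerate}
\item $\Pr[i\in S]=\min\{1,\alpha y_i\}$ for every facility $i$;
\item $\Exp[D_r(j,S)]\le\alpha D_r(j,y)$ for every client $j$ and every integer $r\le y(F)$.
\end{enumerate}
\end{theorem}

To split facilities freely, we represent facility $i$ by an interval of length $\min\{y_i,1/\alpha\}$, all of whose \emph{points} are located at $i$. Every set of points that we consider is a finite union of intervals, and sets of length zero are ignored. The \emph{volume} of a set is its total length.

During the algorithm, each point is either alive or deleted, and has an integer \emph{age}. A living point of age $n$ has weight density $g_n$ and mass density $m_n$. The \emph{weight} $w(Y)$ and the \emph{mass} $z(Y)$ of a set $Y$ are the integrals of these densities over the living points of $Y$. Weight is volume times the current scaling factor, and it decides which sets can become bundles. Mass is the opening probability that has not yet been spent.

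We define $g_n$ and $m_n$ in Section~\ref{sec:weights} and construct the bundles in Section~\ref{sec:bundles}. Section~\ref{sec:round} turns the bundles into a set of distinct facilities, and Section~\ref{sec:analysis} bounds the service cost.

\subsection{Construction of the Weights}\label{sec:weights}

Fix $\theta=0.01$ and $\rho=0.765$. Define a sequence of target factors by
\[
h_0=1.91,\qquad h_{n+1}=0.9927\,h_n\quad(n<24),\qquad h_{n+1}=\max\{0.9953\,h_n,\ 4/3\}\quad(n\ge24),
\]
and let
\begin{equation}\label{eq:rec}
m_0=\alpha,\qquad g_n=\max\{h_n,m_n\},\qquad m_n=\theta g_n+(1-\theta)m_{n+1},
\end{equation}
where the last equation defines $m_{n+1}$. Besides \eqref{eq:rec}, we need only the following properties.

\begin{lemma}\label{lem:weights}
The sequences $g_n$ and $m_n$ are nonincreasing, and they are constant from $n=63$ on. For all $n$,
\begin{enumerate}
\item[(a)] $4/3\le m_n\le g_n\le g_0=1.91$;
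\item[(b)] $m_n\ge\rho g_n$;
\item[(c)] $g_n\ge a-\lambda\theta\sum_{k<n}g_k$, both for $(a,\lambda)=(1.91,\,0.73)$ and for $(a,\lambda)=(1.8,\,0.47)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $g_n\ge m_n$, we have $m_{n+1}\le m_n$, and so $g_n$ is nonincreasing as well. Let $\bar h_n=\sum_{k\ge0}\theta(1-\theta)^kh_{n+k}$. We have $h_{24}=1.60201\ldots$, and $h_n=4/3$ exactly when $n\ge63$. Summing three geometric series,
\[
\bar h_0=\frac{h_0-0.99^{24}h_{24}}{1.7227}
+0.99^{24}h_{24}\,\frac{1-(0.99\cdot0.9953)^{39}}{1.4653}
+\frac43\cdot0.99^{63}=1.4619\ldots,
\]
so $\rho h_0<\bar h_0<\alpha$.

We claim that $m_n\ge\bar h_n$ for all $n$. This holds for $n=0$; suppose it holds for $n$. If $g_n=h_n$, compare \eqref{eq:rec} with $\bar h_n=\theta h_n+(1-\theta)\bar h_{n+1}$. Otherwise $m_{n+1}=m_n\ge\bar h_n\ge\bar h_{n+1}$. The claim gives (a), and hence $g_n=m_n=m_{n+1}$ for $n\ge63$.

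The ratios $h_{n+1}/h_n$ are nondecreasing, so $\bar h_n/h_n\ge\bar h_0/h_0>\rho$. Together with the claim, this gives (b).

As $g_k\ge h_k$, for (c) it suffices to show $h_n+\lambda\theta\sum_{k<n}h_k\ge a$. For $\lambda=0.73$ the left side is nondecreasing in $n$ and starts at $1.91$. For $\lambda=0.47$ it is smallest at $n=24$, where it equals $h_{24}+\frac{0.47}{0.73}(h_0-h_{24})=1.8003\ldots$.
\end{proof}

\subsection{Construction of the Family $\mU$}\label{sec:bundles}

A \emph{bundle} is a probability measure $\mu$ on points. It \emph{meets} a set $Y$ if $\mu(Y)>0$.

Suppose that the total weight is at least $1$. For a client $c$, sort the living points by distance from $c$, keeping the points of each facility consecutive, and let $A_c$ be the prefix of weight exactly $1$. Let $\dmax(c)$ be the largest distance from $c$ to $A_c$, and let $\dav(c)$ be the average distance with respect to $w$. Algorithm~\ref{alg:bundles} builds the list $\mU$ of bundles. In it, $z'$ denotes the mass that would result from adding one to the age of every point of $A$.

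\begin{algorithm}[ht]
\caption{Constructing $\mU$}\label{alg:bundles}
\begin{algorithmic}[1]
\STATE Make every point alive with age $0$, and let $\mU$ be empty.
\WHILE{the total weight is at least $1$}
\IF{some facility $i$ has $w(i)>1$}
\STATE (\emph{Heavy round.}) Let $K$ be the set of living points of $i$, and choose $A\subset K$ with $w(A)=1$.
\STATE Let $p=\big(z(K)-z'(K)\big)/\big(1-z'(K)\big)$, and let $\mu$ be $z'+(z-z')/p$ restricted to $K$.
\ELSE
\STATE (\emph{Ordinary round.}) Choose a client $c$ minimizing $\dmax(c)+\dav(c)$, and let $K=A=A_c$.
\STATE Let $p=\theta$, and let $\mu$ be $w$ restricted to $K$.
\ENDIF
\STATE With probability $p$ (\emph{success}), append $\mu$ to $\mU$ and delete $K$.
\STATE Otherwise (\emph{failure}), add one to the age of every point of $A$.
\ENDWHILE
\STATE Append a last bundle, equal to $z$ on the living points, with the remaining probability on a dummy facility at infinite distance. Delete all points.
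\end{algorithmic}
\end{algorithm}

By \eqref{eq:rec}, we have $z=\theta w+(1-\theta)z'$ on $A$. Since $w(A)=1$, a failure lowers the total mass by
\begin{equation}\label{eq:drop}
z(A)-z'(A)=\theta\big(1-z'(A)\big)=\frac{\theta\,(1-z(A))}{1-\theta}\le\frac{\theta(1-\rho)}{1-\theta},
\end{equation}
where the inequality is Lemma~\ref{lem:weights}(b). In a heavy round $z(A)<z(K)\le1$, so this amount is positive. It follows that $p$ is well defined, that $\theta\le p\le 1$, and that $\mu(K)=1$. A facility with $y_i\ge1/\alpha$ has mass $1$, so its first heavy round has $p=1$ and makes it a bundle by itself. In both kinds of round,
\begin{equation}\label{eq:step}
z=p\mu+(1-p)z'\ \text{ and }\ z'\le z\ \text{ on }K,\qquad\text{and nothing changes outside }K.
\end{equation}
The last step also has this form, with $p=1$ and $K$ the set of all living points.

The \emph{load} of facility $i$ is $L_i=\sum_{\mu\in\mU}\mu(i)$.

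\begin{lemma}\label{lem:structure}
Algorithm~\ref{alg:bundles} runs in expected polynomial time. Moreover,
\begin{enumerate}
\item[(a)] $L_i\le1$ always, and $\Exp[L_i]=\min\{1,\alpha y_i\}$;
\item[(b)] each bundle contains at most one facility that also occurs in a later bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
Weights never increase, so all heavy rounds precede all ordinary rounds. A facility deleted in a heavy round lies in one bundle only. Any other facility has weight at most $1$ when the heavy rounds end, and this weight bounds its load. By \eqref{eq:step}, the current load of $i$ plus $z(i)$ is a bounded martingale, and it starts at $\min\{1,\alpha y_i\}$.

Since loads are at most $1$, at most $|F|$ rounds succeed. As $p\ge\theta$, the expected number of rounds is at most $100|F|$. Each round splits at most one interval and the densities take at most $64$ values each, so all numbers have length polynomial in the input size and the number of rounds. At the end $z=0$, which gives (a). For (b), note that only the last facility of a prefix $A_c$ can have living points outside $A_c$.
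\end{proof}

For the analysis, whenever a bundle $\mu$ is appended we draw a point from $\mu$ and call it the \emph{winner} of the bundle. The algorithm does not look at the winners, so they are independent given $\mU$. Let $N(Y)$ be the number of winners drawn so far that lie in $Y$. For an integer $r$ and a real $v\ge0$, put
\[
\psi_r(v)=\Exp\big[(r-\Poi(v))^+\big]=e^{-v}\sum_{0\le k<r}(r-k)\frac{v^k}{k!},
\]
where $\Poi(v)$ is a Poisson variable of mean $v$. The next lemma says that the random scaling costs nothing compared with Poisson sampling.

\begin{lemma}\label{lem:poisson}
For every fixed set $Y$ of points and every integer $r$, the quantity $\psi_{r-N(Y)}(z(Y))$ is a supermartingale. In particular, if $Y$ has volume $V$, then at the end $\Exp[(r-N(Y))^+]\le\psi_r(\alpha V)$.
\end{lemma}

\begin{proof}
Consider one step. Let $s=\mu(Y)$, $v=z(Y\cap K)$ and $v'=z'(Y\cap K)$, so that $v=ps+(1-p)v'$ and $v'\le v$. The function $f(n)=\psi_{r-N(Y)-n}(z(Y\setminus K))$ is convex in $n$. Before the step our quantity is $\Exp f(\Poi(v))$. After the step its expectation is
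\[
p\big((1-s)f(0)+sf(1)\big)+(1-p)\,\Exp f(\Poi(v')).
\]
The two expressions agree when $f$ is affine, so we may subtract an affine function and assume $f(0)=f(1)=0$. Then $f$ is nonnegative and nondecreasing, and $(1-p)\Exp f(\Poi(v'))\le\Exp f(\Poi(v))$. The last claim follows by optional stopping for nonnegative supermartingales.
\end{proof}

\subsection{Rounding}\label{sec:round}

Let $W$ be the multiset of facilities at which the winners lie. We cannot simply open $W$, because it may contain a facility twice. In this section we regard bundles as distributions on facilities.

\begin{lemma}\label{lem:distinct}
Given $\mU$, we can sample in polynomial time a set $S$ with $\Pr[i\in S]=L_i$ for all $i$, such that
\[
\Exp f(|S\cap B|)\le\Exp f(|W\cap B|)
\]
for every $B\subseteq F$ and every convex function $f$. Here $|W\cap B|$ counts multiplicities.
\end{lemma}

\begin{proof}
We modify the bundles at random. Each modification keeps all loads at most $1$, keeps property (b) of Lemma~\ref{lem:structure}, preserves the expected loads, and does not increase $\Exp f(|W\cap B|)$. When the supports have become disjoint, we draw one facility from each bundle independently and discard the dummy. The result is $S$.

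Call a facility \emph{shared} if it occurs in at least two bundles. Let $\ell$ be a shared facility whose last occurrence is earliest. Call the bundles containing $\ell$, except the last one, \emph{leaves}. By property (b), no other facility of a leaf occurs in a later bundle. By the choice of $\ell$, such a facility is therefore not shared.

Suppose a leaf gives probability $a$ to $\ell$; then $0<a<1$. Draw a facility $i$ from the leaf conditioned on $i\ne\ell$, and replace the leaf by $a[\ell]+(1-a)[i]$, where $[i]$ is the point mass at $i$. This does not change the overall distribution of $W$. Do this for every leaf. There are now two cases, and each changes only two bundles. The other winners are independent of these two, so it suffices to compare $\Exp f(Z)$, for convex $f$, where $Z$ counts those of the two winners that lie in $B$.

\emph{Case 1: there are two leaves, $a[\ell]+(1-a)[i]$ and $a'[\ell]+(1-a')[i']$.} Note that $a+a'\le1$. With probability $a'/(a+a')$, replace them by
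\[
[i]\qquad\text{and}\qquad(a+a')[\ell]+(1-a-a')[i'].
\]
Otherwise do the same with $i$ and $i'$ exchanged. The expected loads, and hence $\Exp Z$, are unchanged. The two winners are now distinct members of $\{i,i',\ell\}$, so $Z$ is supported on two consecutive integers. Such a variable minimizes $\Exp f(Z)$ among integer variables of the same mean.

\emph{Case 2: the only leaf is $a[\ell]+(1-a)[i]$.} Let $\nu$ be the other bundle containing $\ell$, and let $a'=\nu(\ell)\le1-a$. With probability $a/(1-a')$, replace the leaf by $[\ell]$, and in $\nu$ move the probability $a'$ from $\ell$ to $i$. Otherwise replace the leaf by $[i]$ and keep $\nu$. Again the expected loads are unchanged. Since $Z\in\{0,1,2\}$ and its mean is fixed, we only need that its variance does not increase, or equivalently that $\Pr[Z=2]$ does not increase. Complementing $B$ preserves the variance, so assume $\ell\in B$. If $i\in B$, the distribution of $Z$ is unchanged. If $i\notin B$, let $u=\nu(B\setminus\{\ell\})$. Then $\Pr[Z=2]$ changes from $a(a'+u)$ to $au/(1-a')$, which is no larger because $u\le1-a'$.

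In both cases $\ell$ loses one occurrence and no new facility becomes shared. So property (b) is kept and the process ends after polynomially many steps.
\end{proof}

Lemmas~\ref{lem:structure} and~\ref{lem:distinct} give part 1 of Theorem~\ref{thm:rounding}. Taking $f(n)=(r-n)^+$ and $B=\ball(j,t)$, and integrating over $t$, we also get
\begin{equation}\label{eq:transfer}
\Exp[D_r(j,S)]\le\Exp[D_r(j,W)].
\end{equation}
From now on, winners of different bundles may therefore be treated as different facilities.

\subsection{Analysis}\label{sec:analysis}

Fix a client $j$ and a set $X$ of points whose volume is an integer $r\ge1$. Let $\cost(X)$ be the sum of the $r$ smallest distances from $j$ to the winners of the bundles that meet $X$. Define
\[
X_t=\{u\in X:d(j,u)\le t\},\qquad V(t)=\text{volume of }X_t,\qquad \delta(t)=r-V(t).
\]
These do not change during the algorithm. The fractional cost of $X$ is $\int_Xd(j,u)\,du=\int_0^\infty\delta(t)\,dt$, and our goal is to prove
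\begin{equation}\label{eq:goal}
\Exp[\cost(X)]\le\alpha\int_0^\infty\delta(t)\,dt.
\end{equation}
The client will take its backups from bundles that meet the nearest three quarters of $X$. Accordingly, let
\[
R=\min\{t:V(t)\ge3r/4\},\qquad T=\int_R^\infty\min\{1,4\delta(t)\}\,dt,\qquad
\varphi(v)=\begin{cases}2-v,&v<1,\\0,&v\ge1.\end{cases}
\]
We first bound the distance to one backup.

\begin{lemma}\label{lem:backup}
Consider a round in which $w(X_R)\ge1$ and $K$ intersects $X_R$. Let $s_t=w(A\cap X_t)$ and
\[
b_0=\int_0^R\big(1-s_t+\varphi(w(X_t))\big)\,dt+T.
\]
Let $u$ be drawn from $\mu$, and let $b\ge b_0$. If $\mu(X_b)<1$, then $\Exp[d(j,u)\mid u\notin X_b]\le b$.
\end{lemma}

\begin{proof}
Let $d_*\le R$ be the distance from $j$ to $K\cap X$. We have $s_t=0$ for $t<d_*$, so $d_*\le b_0$. In a heavy round $d(j,u)=d_*$, and we are done.

Consider an ordinary round with center $c$, and let $\pi=\dmax(c)+\dav(c)$. The nearest unit of weight in $X_R$ is at least as far from $j$ as $A_j$, both in maximum and on average. So by the choice of $c$,
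\begin{equation}\label{eq:pi}
\pi\le\dmax(j)+\dav(j)\le\int_0^R\Big(\mathbf 1[w(X_t)<1]+\big(1-w(X_t)\big)^+\Big)dt=\int_0^R\varphi(w(X_t))\,dt .
\end{equation}
Let $s=\mu(X_b)$, which is positive since $b\ge d_*$. Let $M=\Exp[d(j,u)\mid u\notin X_b]$, and let
\[
\Delta=\int_{X_b}(d(j,u)-d_*)\,d\mu=\int_{d_*}^\infty\mu(X_b\setminus X_t)\,dt .
\]
We claim that
\begin{equation}\label{eq:M}
M\le d_*+\pi+\frac{\Delta}{\max\{s,1-s\}} .
\end{equation}
Let $a_{\rm in}$ and $a_{\rm out}$ be the means of $d(c,u)$ conditioned on $u\in X_b$ and on $u\notin X_b$. The triangle inequality gives
\[
M\le d(j,c)+a_{\rm out},\qquad d(j,c)\le d_*+\Delta/s+a_{\rm in},\qquad d(j,c)\le d_*+\dmax(c).
\]
One of $a_{\rm in},a_{\rm out}$ is at most $\dav(c)$ and the other is at most $\dmax(c)$. So the first two inequalities give \eqref{eq:M} for $s\ge1/2$. For $s<1/2$, we use $(1-s)a_{\rm out}=\dav(c)-sa_{\rm in}$ and all three inequalities:
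\begin{align*}
(1-s)M&\le(1-2s)\,d(j,c)+\dav(c)+sd_*+\Delta\\
&\le(1-s)d_*+(1-2s)\dmax(c)+\dav(c)+\Delta\ \le\ (1-s)(d_*+\pi)+\Delta .
\end{align*}
This proves \eqref{eq:M}.

It remains to bound $\mu(X_b\setminus X_t)/\max\{s,1-s\}$. This ratio is at most $(s-s_t)^+/s\le1-s_t$, which we use for $t<R$. It is also at most $2w(X\setminus X_t)\le4\delta(t)$, and hence at most $\min\{1,4\delta(t)\}$, which we use for $t\ge R$. Now \eqref{eq:pi} and \eqref{eq:M} give $M\le b_0$.
\end{proof}

Next we compute how distant a backup the client can afford. For $0\le\delta\le r$, let
\[
H_r(\delta)=1+\frac{\alpha\delta-\psi_r(\alpha(r-\delta))}{\psi_r(\alpha r)} .
\]
We have $H_r(0)=0$. Since $\psi_r'(v)=-\Pr[\Poi(v)<r]$, the function $H_r$ is concave and nondecreasing.

\begin{fact}\label{fact:afford}
If $0\le b\le\int_0^\infty H_r(\delta(t))\,dt$, then $\int_0^b\psi_r(\alpha V(t))\,dt\le\alpha\int_0^\infty\delta(t)\,dt$.
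\end{fact}

Indeed, the left side is at most $\int_0^\infty\big(\psi_r(\alpha V(t))-\psi_r(\alpha r)\big)dt+b\,\psi_r(\alpha r)$, and the fact follows from the definition of $H_r$.

\begin{lemma}\label{lem:numbers}
For every $r\ge2$ we have $H_r(1/2)\ge2$ and $H_r(5/4)\ge3$. For $r=1$,
\[
H_1(1/4)\ge1.138,\qquad H_1(3/8)\ge1.638,\qquad H_1(1-1/1.91)\ge2,\qquad H_1(1)\ge3 .
\]
\end{lemma}

\begin{proof}
The inequality $H_r(\delta)\ge\beta$ is the same as
\begin{equation}\label{eq:scalar}
\psi_r(\alpha(r-\delta))+(\beta-1)\,\psi_r(\alpha r)\le\alpha\delta .
\end{equation}
For $\beta\ge1$ it only becomes easier as $\alpha$ grows, so let $\alpha=\alpha_*$. Then $H_1(\delta)=1+\alpha\delta e^{\alpha}-e^{\alpha\delta}$, and the four values are $1.1381\ldots$, $1.6387\ldots$, $2.0028\ldots$ and exactly $3$. The last one is the equation that defines $\alpha_*$.

For $r=2,3,4$ we have the following values, rounded up.
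\begin{center}
\begin{tabular}{c|ccc}
$r$&$\psi_r(\alpha r)$&$\psi_r(\alpha(r-1/2))$&$\psi_r(\alpha(r-5/4))$\\\hline
2&0.2641&0.4673&1.034\\
3&0.2658&0.4387&0.881\\
4&0.2564&0.4059&0.772
\end{tabular}
\end{center}
As $\alpha/2>0.7315$ and $5\alpha/4>1.828$, they give \eqref{eq:scalar} in both cases.

For larger $r$ it suffices to show that $\psi_{r+1}(v+\alpha)\le\psi_r(v)$ whenever $r\ge4$ and $0\le v\le\alpha r$. Let $Q(x)=\Pr[\Poi(x)\le r]$. Then $\psi_{r+1}=\psi_r+Q$ and $\psi_{r+1}'=-Q$, so we need $\int_0^\alpha Q(v+x)\,dx\ge Q(v)$. We have $-Q'(x)=\Pr[\Poi(x)=r]$. For $0<x\le\alpha(r+1)$ it follows that
\[
\frac{Q(x)}{-Q'(x)}\ge1+\frac rx+\frac{r(r-1)}{x^2}+\frac{r(r-1)(r-2)}{x^3}
\ge1+\frac4{5\alpha}+\frac{12}{(5\alpha)^2}+\frac{24}{(5\alpha)^3}>\frac1{0.55}.
\]
Hence $\int_0^\alpha Q(v+x)\,dx\ge Q(v)\int_0^\alpha e^{-0.55x}dx$, and the last integral is $1.005\ldots$.
\end{proof}

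We can now prove \eqref{eq:goal}. For $r\ge2$, it is enough that the scaling factors stay between $4/3$ and $2$.

\begin{lemma}\label{lem:large}
Inequality \eqref{eq:goal} holds for $r\ge2$.
\end{lemma}

\begin{proof}
A successful round deletes mass at most $1$, and hence volume at most $3/4$. So, as long as fewer than $r$ bundles have met $X_R$,
\[
w(X_t)\ge\tfrac43V(t)-(r-1)\qquad\text{for all }t\le R .
\]
In particular $w(X_R)\ge1$, and the loop continues. Thus the loop creates at least $r$ bundles that meet $X_R$. Call the first $r$ of them \emph{backups}.

Let $\beta(\delta)=\min\{4\delta,\ \frac43(1+\delta),\ 3\}$ and $b=\int_0^\infty\beta(\delta(t))\,dt$. The function $\beta$ interpolates linearly between the points $(0,0)$, $(\frac12,2)$ and $(\frac54,3)$, and is constant afterwards. By Lemma~\ref{lem:numbers}, and since $H_r$ is concave and nondecreasing, $\beta\le H_r$.

Consider a round that creates a backup, and let $t<R$. Since $r\ge2$, we have $\delta(t)>1/2$ and $w(X_t)\ge\frac53-\frac43\delta(t)$. Therefore $1+\varphi(w(X_t))\le\beta(\delta(t))$. For $t\ge R$ we have $\min\{1,4\delta(t)\}\le\beta(\delta(t))$. So $b\ge b_0$, and Lemma~\ref{lem:backup} applies to every backup.

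Connect $j$ to the nearest $\min\{r,N(X_b)\}$ winners in $X_b$. If $N(X_b)<r$, then at least $r-N(X_b)$ backups have their winners outside $X_b$, and we connect $j$ to the first $r-N(X_b)$ of these winners. Condition on $\mU$ and on which bundles have their winners in $X_b$. The winners remain independent, so by Lemma~\ref{lem:backup} each of the additional connections has expected length at most $b$. If each of them cost exactly $b$, the total cost would be $\int_0^b(r-N(X_t))^+dt$. Hence, by Lemma~\ref{lem:poisson},
\[
\Exp[\cost(X)]\le\int_0^b\Exp\big[(r-N(X_t))^+\big]\,dt\le\int_0^b\psi_r(\alpha V(t))\,dt ,
\]
and Fact~\ref{fact:afford} completes the proof.
\end{proof}

For $r=1$ the client cannot afford the backup distance that the floor $4/3$ guarantees. We start with a smaller estimate of this distance and raise it after each failure. The chance of a success pays for the increase.

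\begin{lemma}\label{lem:unit}
Inequality \eqref{eq:goal} holds for $r=1$.
\end{lemma}

\begin{proof}
Say that $j$ is \emph{waiting} until the first bundle that meets $X_R$ is created. While $j$ waits, all of $X_R$ is alive, so $w(X_R)\ge\frac43\cdot\frac34=1$. Thus the wait ends inside the loop.

\emph{The potential.} For $t<R$, let $(a_t,\lambda_t)=(1.91,\,0.73)$ if $V(t)\le5/8$, and $(a_t,\lambda_t)=(1.8,\,0.47)$ otherwise. While $j$ waits, we maintain a number $v_t$. It starts at $a_tV(t)$, and each failure lowers it by $\lambda_t\theta s_t$, where $s_t=w(A\cap X_t)$. Integrating Lemma~\ref{lem:weights}(c) over $X_t$ shows that $v_t\le w(X_t)$. Define
\[
\beta_t=\begin{cases}3-v_t,&v_t\le1,\\[2pt] 2\exp\big(-\rho\,(v_t-1)/\lambda_t\big),&v_t>1,\end{cases}
\qquad\qquad b=\int_0^R\beta_t\,dt+T .
\]
Let $P(t)=\mathbf 1[N(X_t)=0]\,e^{-z(X_t)}$. This is nonincreasing in $t$, and for each $t$ it is a supermartingale by Lemma~\ref{lem:poisson}. The potential is
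\[
\Phi=\int_0^bP(t)\,dt\quad\text{while $j$ waits},\qquad\qquad
\Phi=\int_0^{d(j,u)}P(t)\,dt\quad\text{afterwards},
\]
where $u$ is the winner of the bundle that ends the wait. When the algorithm stops, $\Phi$ is the distance from $j$ to the nearest among $u$ and the winners in $X$, so $\Phi\ge\cost(X)$. It suffices to show that $\Phi$ starts at no more than $\alpha\int_0^\infty\delta(t)\,dt$ and is a supermartingale.

\emph{The initial value.} At the start, $\beta_t$ is a function of $V=V(t)$ that is convex and decreasing on each of three intervals. The table compares its end values, rounded up, with the bounds of Lemma~\ref{lem:numbers}.
\begin{center}
\begin{tabular}{c|ccc}
range of $V$&$[0,\ 1/1.91]$&$[1/1.91,\ 5/8]$&$(5/8,\ 3/4)$\\\hline
$\beta_t$ at the two ends&$3,\ \ 2$&$2,\ \ 1.633$&$1.632,\ \ 1.132$\\
lower bounds on $H_1(1-V)$&$3,\ \ 2$&$2,\ \ 1.638$&$1.638,\ \ 1.138$
\end{tabular}
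\end{center}
Since $H_1$ is concave, $\beta_t\le H_1(\delta(t))$ for all $t<R$. For $t\ge R$ we have $\delta(t)\le1/4$, and so $4\delta(t)\le H_1(\delta(t))$. Initially $P(t)=\psi_1(\alpha V(t))$, and Fact~\ref{fact:afford} gives the required bound. Note also that $\beta_t\ge1$ at the start, and that $\beta_t$ never decreases.

\emph{One round.} If $j$ is no longer waiting, or if $K$ does not intersect $X_R$, then the upper limit of the integral is unchanged and $\Phi$ does not increase in expectation. So consider a round in which $j$ is waiting and $K$ intersects $X_R$. We mark values after a success by $\mathsf s$ and values after a failure by $\mathsf f$. Let
\[
q=e^{-\rho\theta},\qquad \beta^0_t=1-s_t+\varphi(w(X_t)),\qquad b_0=\int_0^R\beta_t^0\,dt+T .
\]
We claim that for every $t<R$,
\begin{equation}\label{eq:beta}
\beta^0_t\le\beta_t\le\beta_t^{\mathsf f}\qquad\text{and}\qquad q\,\beta_t^{\mathsf f}+(1-q)\,\beta^0_t\le\beta_t .
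\end{equation}
If $v_t\le1$, then $v_t\le w(X_t)$ gives $\beta^0_t\le\beta_t-s_t$, while $\beta^{\mathsf f}_t=\beta_t+\lambda_t\theta s_t$. The claim follows from $\lambda_t\theta\le\rho\theta\le(1-q)/q$. If $v_t>1$, then $w(X_t)>1$, so $\beta_t^0=1-s_t\le(1-s_t)\beta_t$. As a function of $v_t$, the value $\ln\beta_t$ is $(\rho/\lambda_t)$-Lipschitz on the whole line, because $\rho/\lambda_t>1/2$. Hence $\beta_t^{\mathsf f}\le q^{-s_t}\beta_t$. The claim now follows from Bernoulli's inequality $q^{1-s_t}\le1-(1-q)(1-s_t)$. Integrating \eqref{eq:beta}, we obtain
\begin{equation}\label{eq:b}
b_0\le b\le b^{\mathsf f}\qquad\text{and}\qquad q\,(b^{\mathsf f}-b_0)\le b-b_0 .
\end{equation}

After a success with winner $u$, we have $P^{\mathsf s}(t)=\mathbf 1[u\notin X_t]\,\widetilde P(t)$. Here $\widetilde P(t)=\mathbf 1[N(X_t)=0]\,e^{-z(X_t\setminus K)}$ is evaluated before the round; it is nonincreasing in $t$ and does not depend on $u$. Thus $\Phi^{\mathsf s}=\int_0^{d(j,u)}\widetilde P(t)\,dt$ is a concave nondecreasing function of $d(j,u)$. If $u\in X_{b_0}$, it equals $\int_0^{b_0}P^{\mathsf s}(t)\,dt$. Conditioned on $u\notin X_{b_0}$, Lemma~\ref{lem:backup} and Jensen's inequality bound its mean by $\int_0^{b_0}\widetilde P(t)\,dt=\int_0^{b_0}P^{\mathsf s}(t)\,dt$. Altogether,
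\[
\Exp[\Phi^{\mathsf s}]\le\int_0^{b_0}\Exp[P^{\mathsf s}(t)]\,dt .
\]
For a failure, $p\ge\theta$ and \eqref{eq:drop} give
\[
(1-p)P^{\mathsf f}(t)\le(1-\theta)\,e^{\theta(1-\rho)/(1-\theta)}P(t)\le e^{-0.00767}P(t)\le q\,P(t).
\]
Lemma~\ref{lem:poisson} says that $p\,\Exp[P^{\mathsf s}(t)]+(1-p)P^{\mathsf f}(t)\le P(t)$. Therefore
\[
p\,\Exp[\Phi^{\mathsf s}]+(1-p)\,\Phi^{\mathsf f}\le\int_0^{b_0}P(t)\,dt+q\int_{b_0}^{b^{\mathsf f}}P(t)\,dt\le\int_0^bP(t)\,dt=\Phi ,
\]
where the second inequality uses \eqref{eq:b} and the monotonicity of $P$. So $\Phi$ is a nonnegative supermartingale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Only part 2 remains. Let $x$ attain the minimum in \eqref{eq:D}, and let $O=\{i:x_i>1/\alpha\}$. Each facility of $O$ forms a bundle by itself, and connecting $j$ to all of $O$ costs at most $\alpha\sum_{i\in O}d(i,j)x_i$. If $|O|\ge r$, this already bounds $D_r(j,W)$.

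Otherwise $\sum_{i\notin O}x_i\ge r-|O|$, and $x_i\le\min\{y_i,1/\alpha\}$ for $i\notin O$. So there is a set $X$ of volume $r-|O|$ that avoids $O$ and takes volume at most $x_i$ from each $i\notin O$. The bundles of $O$ do not meet $X$. By Lemmas~\ref{lem:large} and~\ref{lem:unit},
\[
\Exp[D_r(j,W)]\le\alpha\sum_{i\in O}d(i,j)x_i+\Exp[\cost(X)]\le\alpha D_r(j,y).
\]
By \eqref{eq:transfer}, the same bound holds for $S$. In particular $|S|\ge r$ with probability one, so the solution in Theorem~\ref{thm:main} is feasible.
\end{proof}

\section{Bifactor Guarantees}

An algorithm is a $(\gamma,\gamma')$-approximation if its cost is at most $\gamma$ times the opening cost plus $\gamma'$ times the service cost of every solution. Already for UFL, $\gamma'<1+2e^{-\gamma}$ is impossible unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log n)})$~\cite{JMS02}. Random augmentation, as used for UFL in~\cite{HMM26}, lets us match this bound for \ftfl\ for all $\gamma\ge\alpha_*$. One solves \eqref{eq:lp} with its two parts multiplied by $\gamma$ and $1+2e^{-\gamma}$, and applies the following theorem.

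\begin{theorem}\label{thm:bifactor}
For every $\gamma\ge\alpha_*$ and $y\in[0,1]^F$, we can sample in expected polynomial time a set $S$ such that $\Pr[i\in S]\le\gamma y_i$ for all $i$, and $\Exp[D_r(j,S)]\le(1+2e^{-\gamma})D_r(j,y)$ for all $j$ and all integers $r\le y(F)$.
\end{theorem}

\begin{proof}
Start from the set $S$ of Theorem~\ref{thm:rounding} with $\alpha=\alpha_*$. For a period of length $\gamma-\alpha_*$, add each facility $i$ to $S$ independently at rate $y_i$. Then $\Pr[i\in S]\le\gamma y_i$.

Fix $B=\ball(j,t)$, and let $\xi=(r-|S\cap B|)^+$ and $\delta=(r-y(B))^+$. When $\xi>0$, it drops by one at rate $y(B\setminus S)\ge y(B)-|S\cap B|\ge\xi-\delta$. So the time derivative of $\Exp[\xi]$ is at most $-(\Exp[\xi]-\delta)$, and the final value of $\Exp[\xi]-\delta$ is at most $e^{\alpha_*-\gamma}$ times its initial value. Integrating over $t$,
\[
\Exp[D_r(j,S)]-D_r(j,y)\le e^{\alpha_*-\gamma}(\alpha_*-1)D_r(j,y)=2e^{-\gamma}D_r(j,y).\qedhere
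\]
\end{proof}

For UFL this trade-off is attained all the way down to $\gamma=1$~\cite{OAI26,HMM26}, and the ratio $\alpha_*$ was derived from that end point. With fault tolerance, Theorem~\ref{thm:bifactor} fails at $\gamma=1$. One client with a large requirement can act as a cardinality constraint, and this brings in the standard gap example for $k$-median~\cite{JMS02}.

\begin{fact}\label{fact:barrier}
For every $\gamma'<2$ there are a metric and a vector $y$ for which no random set $S$ satisfies both $\Pr[i\in S]\le y_i$ for all $i$, and $\Exp[D_r(j,S)]\le\gamma'D_r(j,y)$ for all $j$ and all $r\le y(F)$.
\end{fact}

\begin{proof}
Take a star with $k+1$ unit edges, with a facility at every vertex and a client at every leaf. Let $y$ be $1/k$ at the center and $1-1/k$ at each leaf, so that $y(F)=k$. The bound for $r=k$ forces $|S|\ge k$. Since $\Exp|S|\le k$, we have $|S|=k$ with probability one. Every such set has $\sum_jD_1(j,S)=2$, while $\sum_jD_1(j,y)=1+1/k$. Now let $k$ grow.
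\end{proof}

\end{document}
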